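\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}

\begin{document}

\title{The steady Prandtl system with prescribed displacement thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with the steady Prandtl system in which the displacement thickness is given and the pressure is unknown. Catherall and Mangler observed numerically in 1966 that this formulation removes the Goldstein singularity. We prove this up to the separation point, for data of any size. For a smooth increasing inflow and a positive Lipschitz displacement thickness, we first show that there is a unique maximal attached solution, and that it can end only where the wall shear vanishes. We then show that at such a point $x_*$ the pressure gradient has a finite positive limit and the wall shear is $O(x_*-x)$. In particular, the square-root law never occurs.
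\end{abstract}

\textbf{MSC-classification}: 35Q35, 76D10, 35K65, 35B50.

\section{Introduction}

The steady flow of a slightly viscous fluid near a wall is described by Prandtl's system
\begin{equation}\label{P}
\begin{cases}
uu_x+vu_y-u_{yy}+p'(x)=0,\quad u_x+v_y=0,\qquad x,y>0,\\
u|_{y=0}=v|_{y=0}=0,\quad u|_{x=0}=u_0,\quad \lim_{y\to\infty}u=U(x),
\end{cases}
\end{equation}
where $p=-U^2/2$. In the classical problem the pressure $p$ is given. Oleinik proved local well-posedness for positive inflows, and global well-posedness when $p'\le0$, see \cite{OS}. When $p'>0$, the wall shear $\tau(x)=u_y(x,0)$ may vanish at a finite point $x_*$, called the separation point. Goldstein \cite{G} and Stewartson \cite{St} found by formal expansions that the solution is then singular, with
\[
\tau(x)\sim C\sqrt{x_*-x}.
\]
A first description of the flow near $x_*$, due to Caffarelli and E, was announced in \cite{E}. Dalibard and Masmoudi \cite{DM} proved the square-root law for well-prepared data. Shen, Wang and Zhang \cite{SWZ} obtained the bound $\tau\le C(x_*-x)^{1/4}$ for general monotone data. Recently, Duong, Ghoul, Iyer and Maekawa \cite{DGIM} showed that the square-root law is stable, and constructed finely tuned solutions with $\tau\sim C(x_*-x)^{\ell/2}$ for each integer $\ell\ge2$.

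In contrast, Catherall and Mangler \cite{CM} treated $p$ as an unknown and prescribed the displacement thickness
\begin{equation}\label{DT}
\int_0^\infty\Big(1-\frac{u(x,y)}{U(x)}\Big)dy=\delta(x).
\end{equation}
Their computations showed no singularity at separation. This finding underlies the inverse and interactive boundary layer methods of aerodynamics. We refer to Dalibard, Dietert, G\'erard-Varet and Marbach \cite{DDGM} for an account, and for instability results on the unsteady version of \eqref{P}--\eqref{DT}. The related steady triple-deck system has been studied near Couette flow by Iyer and Maekawa \cite{IMa} and by Dong, Wang, Wu and Zhang \cite{DWWZ}. Reversed flows with given pressure are treated by Iyer and Masmoudi \cite{IM} and by Dalibard, Marbach and Rax \cite{DMR}. To our knowledge, neither the well-posedness of \eqref{P}--\eqref{DT} up to separation nor the absence of the singularity has been proved.

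Our aim is to prove both, with no smallness or concavity assumption. The obstacle is that $p'$ is a Lagrange multiplier, about which nothing is known in advance. Formally it is the wall value of $u_{yy}$, but the equation for $u_{yy}$ has a quadratic term of the wrong sign and gives no upper bound. We get around this by the following observation.
\begin{itemize}
\item The parabolic flows $u=ty+my^2/2$, $t\ge0$, define a slope field in von Mises variables. If the shear $u_y$ lies on one side of this field, it can touch the field for the first time only when $p'=m$. At that station the derivative of \eqref{DT} can be estimated from one side, which rules out the contact.
\end{itemize}
This comparison bounds $p'$, keeps it away from zero near separation, and shows that it has a limit. The rate of the wall shear then follows from a blow-up argument and a Liouville theorem.

Several tools come from earlier work. Comparison with a complete family of stationary solutions is classical for one-dimensional parabolic equations, see \cite{Ga}. The minimum principle for $u_{yy}$ is used for given pressure in \cite{SWZ}. Our uniqueness proof is related to the quotient estimates of Guo and Iyer \cite{GI}, and the blow-up argument follows the method of Simon \cite{Si}. For the regularized problem we absorb the scalar multiplier into the unknown, recover it from the constraint inside a contraction, and stitch local solutions by a uniform bound. This scheme is used for backward stochastic equations with a mean constraint in \cite{HHLLW}.

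Section 2 contains the setting and the main results. In Section 3 we solve the problem over a slowly moving wall and prove the comparison principle. Well-posedness for the fixed wall is obtained in Section 4, and the separation point is studied in Section 5. The Liouville theorem is proved in the Appendix.

\subsubsection*{Notation.}
The letters $c,C$ denote positive constants, and $A\asymp B$ means $cB\le A\le CB$. The variable $x$ plays the role of time, and $\mathcal C^r$ is the parabolic H\"older space of order $r$. We use freely the maximum principles and the Krylov--Safonov, $L^r$ and Schauder estimates for linear uniformly parabolic equations \cite{L}.

\section{The Prandtl system with unknown pressure}

The data satisfy the following assumptions.
\begin{itemize}
\item[$(H_u)$] $u_0\in C^\infty[0,\infty)$, $u_0(0)=u_0'''(0)=0$ and $u_0'>0$ on $[0,\infty)$. For some $U_0>0$, the function $U_0-u_0$ and its first three derivatives decay exponentially.
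\item[$(H_\delta)$] $\delta:[0,\infty)\to(0,\infty)$ is locally Lipschitz and $\delta(0)=\int_0^\infty(1-u_0/U_0)dy$.
\end{itemize}
The condition $u_0'''(0)=0$ is the usual compatibility condition of \cite{OS}.

We use the von Mises variables $(x,\psi)$, where $\psi=\int_0^yu\,dy$, and set
\[
E=\frac{u^2}2,\qquad H=\frac{u^2}2+p,\qquad \om=E_\psi=u_y,\qquad q=u\om_\psi=u_{yy}.
\]
The problem \eqref{P}--\eqref{DT} becomes
\begin{equation}\label{VM}
\begin{cases}
E_x=q-p',\qquad E(x,0)=0,\qquad H(x,\infty)=0,\\[1mm]
\displaystyle\int_0^\infty\Big(\frac1u-\frac1U\Big)d\psi=\delta(x),\qquad U=\sqrt{-2p},
\end{cases}
\end{equation}
with $E(0,\cdot)$ determined by $u_0$. It implies
\begin{equation}\label{eqs}
H_x=uH_{\psi\psi},\qquad \om_x=q_\psi=(u\om_\psi)_\psi,\qquad q_x=uq_{\psi\psi}+\frac{q(q-p')}{u^2}.
\end{equation}
Suppose that $u$, $1/u$ and $p'$ are bounded on a rectangle. By the first equation, all $\psi$-derivatives of $E$ are then bounded and Lipschitz on smaller rectangles with the same final value of $x$. We refer to this as the \emph{interior estimates}.

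\begin{definition}{\upshape
An \emph{attached solution} on $[0,X)$ is a pair $(E,p)$ solving \eqref{VM} with the following properties. The function $p$ is negative and locally Lipschitz. The functions $E$ and $\om$ are continuous on $[0,X)\times[0,\infty)$, and $\om>0$ there. The function $H$ is $C^{1,2}$ for $x,\psi>0$. For each $X'<X$ there are $C,\beta>0$ such that $|H|+\om+|q|\le Ce^{-\beta\psi}$ for $x\le X'$.}
\end{definition}

The physical variables are recovered from $v=uy_x$ and
\begin{equation}\label{y}
y(x,\psi)=\int_0^\psi\frac{d\psi'}u=\delta(x)+\frac\psi U-\int_\psi^\infty\Big(\frac1u-\frac1U\Big)d\psi'.
\end{equation}
Then \eqref{P} holds almost everywhere, the condition $v|_{y=0}=0$ being understood as $\psi|_{y=0}=0$.

Our first result is well-posedness up to separation.

\begin{theorem}\label{T1}
Assume $(H_u)$ and $(H_\delta)$. There are $x_*\in(0,\infty]$ and an attached solution on $[0,x_*)$ of which every attached solution is a restriction. For each finite $X$, the functions $U$, $1/U$, $p'$ and $u_y$ are bounded for $x<\min(X,x_*)$. If $x_*<\infty$, then $E$ and $\om$ extend continuously to $x=x_*$, and $\tau(x_*)=0$.
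\end{theorem}

The second result excludes the Goldstein singularity.

\begin{theorem}\label{T2}
Assume $(H_u)$, $(H_\delta)$ and $x_*<\infty$.
\begin{itemize}
\item[\rm(i)] As $x\uparrow x_*$, $p'(x)$ has an essential limit $m\in(0,\infty)$. Moreover,
\[
u(x,y)=\tau(x)y+\big(\tfrac m2+o(1)\big)y^2\qquad\text{as }(x,y)\to(x_*,0).
\]
\item[\rm(ii)] There is a constant $C$ such that $\tau(x)\le C(x_*-x)$.
\item[\rm(iii)] If $\delta$ has a left derivative at $x_*$, so do $\tau$ and each $y(\cdot,\psi)$, and
\[
\tau'(x_*)=-m\lim_{\psi\downarrow0}y_x(x_*,\psi).
\]
\end{itemize}
\end{theorem}

Separation does take place for simple data.

\begin{proposition}\label{T3}
Assume $(H_u)$ and $u_0''(0)>0$, and let $\delta(x)=\delta(0)+Kx$ satisfy $(H_\delta)$. Then $x_*\le1/K$ for all large $K$.
\end{proposition}

\begin{remark}{\upshape
We do not continue the solution into the region of reversed flow, where the equation changes type. Nor do we claim that $\tau'(x_*)\neq0$.}
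\end{remark}

\section{The case of a moving wall}

In this section the wall has a small speed $\e>0$. Thus we consider \eqref{VM} with
\[
u=\sqrt{\e^2+2E},\qquad H=\frac{u^2}2+p.
\]
The equations \eqref{eqs} are unchanged, and $q(x,0)=p'(x)$. The derivative of the constraint is
\begin{equation}\label{dd}
\delta'=\int_0^\infty\Big(\frac{p'-q}{u^3}-\frac{p'}{U^3}\Big)d\psi.
\end{equation}
After an integration by parts, this reads
\begin{equation}\label{pp}
p'\int_0^\infty(u^{-3}-U^{-3})d\psi=\delta'-\frac\tau{\e^2}+2\int_0^\infty\frac{\om^2}{u^4}d\psi.
\end{equation}

We take the inflow $u_0(y_\e+\cdot)$, where $u_0(y_\e)=\e$. We replace $\delta$ by a smooth positive function $\delta_\e$ such that the constraint and \eqref{dd} hold at $x=0$ with $p'(0)=u_0''(y_\e)$. The required value of $\delta_\e'(0)$ is bounded, because $|u_0''(y)-u_0''(y_\e)|\le Cy^2$ for $y\ge y_\e$. So we may assume that $\delta_\e\to\delta$ locally uniformly, with locally uniformly bounded derivatives. We drop the index $\e$ when no confusion can arise, and fix a small $\beta>0$.

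\begin{lemma}\label{loc}
The problem with moving wall has a solution on some interval $[0,\ell]$, with $e^{\beta\psi}H\in\mathcal C^{5/2}$.
\end{lemma}

\begin{proof}
Let $\widetilde H$ take the initial value and be close to it in the norm $\|e^{\beta\psi}\cdot\|_{\mathcal C^{3/2}}$. Define $\widetilde p=\widetilde H(\cdot,0)-\e^2/2$, and from these $\widetilde u$, $\widetilde U$ and $\widetilde\om$. Inserting them in \eqref{pp} gives a function $p'\in C^{1/4}$, which we integrate from $p(0)=-U_0^2/2$. Then solve
\[
H_x=\widetilde uH_{\psi\psi},\qquad H(x,0)=p(x)+\e^2/2,
\]
with the given initial value. The corner condition holds by the choice of $\delta_\e'(0)$. By the Schauder estimates, $\widetilde H\mapsto H$ is bounded and Lipschitz into the weighted $\mathcal C^{5/2}$ space. For functions vanishing at $x=0$, the $\mathcal C^{3/2}$ norm is at most $C\ell^{1/4}$ times the $\mathcal C^{5/2}$ norm. Hence the map is a contraction of a small ball when $\ell$ is small.
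\end{proof}

Let $[0,X_\e)$ be the maximal interval on which the solution exists with $\tau>0$. There $\om>0$ by the maximum principle, so $u$ can serve as a variable in place of $\psi$, with $d\psi=u\,du/\om$ and $q=\om\om_u$. For a number $m\ge0$, set
\[
\widehat\om=\sqrt{\tau^2+2m(u-\e)},\qquad F=\widehat\om-\om.
\]
Then $(m-q)/\om=F_u+mF/(\om\widehat\om)$ and $F=0$ on the wall. With $u_1=u(x,\psi_1)$, we obtain
\begin{equation}\label{wall}
\int_0^{\psi_1}\frac{m-q}{u^3}d\psi=\frac{F(u_1)}{u_1^2}+\int_\e^{u_1}F\Big(\frac2{u^3}+\frac m{u^2\om\widehat\om}\Big)du.
\end{equation}

We now define the slope field, allowing also $\e=0$. Let $\varphi(x,E)\ge0$ be Lipschitz, and $C^1$ where it is positive. Put
\[
\Phi(x,E)=\int_0^E\frac{\varphi(x,E')}{\sqrt{\e^2+2E'}}dE',\qquad \om_b(E)=\sqrt{2b+2\Phi(x,E)}.
\]
For $\psi,E>0$ define
\[
B(x,\psi,E)=\inf\Big\{b>0:\int_0^E\frac{dE'}{\om_b(E')}\le\psi\Big\},\qquad \Omega=\Omega^\varphi(x,\psi,E)=\om_B(E).
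\]
For fixed $x$, the integral curves of $\overline E_\psi=\Omega(x,\psi,\overline E)$ are called \emph{leaves}. They solve $\overline u\,\overline E_{\psi\psi}=\varphi(x,\overline E)$, and $B$ is constant along them. A leaf with $B>0$ starts from the origin with slope $\sqrt{2B}$. A leaf with $B=0$ starts with zero slope from a point of the axis $E=0$.

\begin{lemma}\label{field}
The function $\Omega$ is continuous in all its arguments, including $\e$ and $\varphi$. It is nondecreasing in $\varphi$ and locally Lipschitz in $(x,E)$. Moreover:
\begin{itemize}
\item[\rm(a)] $\dfrac\varphi{u\Omega}\le\Omega_E\le\dfrac\varphi{u\Omega}+\dfrac\Omega E$ and $|\Omega_x|\le\|\varphi_x\|_\infty\dfrac{u-\e}\Omega$.
\item[\rm(b)] If $\varphi=\alpha(x)\pm\kappa E$ is positive on $[0,E]$, then $\Omega-E\Omega_E\ge\alpha(u-\e)/(3\Omega)$.
\item[\rm(c)] For constants $m\ge0$, $\Omega^m$ increases strictly from $E/\psi$ to $\infty$. An increasing profile with $q\le m$ on $(0,\psi)$ satisfies $\om\le\Omega^m$ at $\psi$. The same holds with both inequalities reversed.
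\end{itemize}
\end{lemma}

\begin{proof}
The integral defining $B$ is continuous in all parameters for $b>0$ and strictly decreasing in $b$. So $B$ is continuous. Also, $\Omega$ is the least $w\ge\sqrt{2\Phi(E)}$ such that
\begin{equation}\label{back}
\int_0^E\big(w^2-2\Phi(E)+2\Phi(E')\big)^{-1/2}dE'\le\psi.
\end{equation}
This gives the monotonicity in $\varphi$. It also gives (c), since $\psi=\int_0^EdE'/\om$ and $(\om^2)_u=2q$ along a profile.

Let $I(E)=\int_0^E\om_b^{-3}dE'$ with $b=B$. Where $B>0$ there is equality in \eqref{back}, and differentiation gives
\[
\Omega_E=\frac\varphi{u\Omega}+\frac1{\Omega^2I},\qquad \Omega\Omega_x=\frac1I\int_0^E\frac{\Phi_x(E)-\Phi_x(E')}{\om_b(E')^3}dE'.
\]
Here $I\ge E/\Omega^3$. Where $B=0$ we have $\Omega=\sqrt{2\Phi}$. The Lipschitz property and (a) follow.

For (b), suppose first that $B>0$. Then $\Omega I(\Omega-E\Omega_E)=N(E)$, where
\[
N=\om_b^2I-E\Big(\frac{\varphi I}u+\frac1{\om_b}\Big).
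\]
At fixed $b$ we have $N(0)=0$ and $N'=(I/u)(\alpha+E\varphi/u^2)\ge\alpha I/u$. Since $I$ is concave,
\[
N(E)\ge\alpha I(E)\int_\e^u\frac{s^2-\e^2}{u^2-\e^2}ds\ge\frac\alpha3I(E)(u-\e).
\]
If $B=0$, then $\Omega(\Omega-E\Omega_E)=2\Phi-E\varphi/u$, whose derivative in $E$ is at least $\alpha/u$.
\end{proof}

We compare the solution with this field on a rectangle $[x_0,x_1]\times[0,\psi_1]$, where $x_1<X_\e$. For $\sigma=\pm1$, put
\[
Z=\sigma\,\frac{\Omega^\varphi(x,\psi,E(x,\psi))-\om(x,\psi)}\psi.
\]
When $Z>0$ for $x=x_0$ and for $\psi=\psi_1$, a zero of $Z$ with the least possible $x$ is called a \emph{first contact}.

\begin{lemma}\label{contact}
Let $\e>0$.
\begin{itemize}
\item[\rm(i)] $Z$ is continuous up to the wall, where $Z=\sigma(\varphi(x,0)-p')/(2\e)$. If $Z(x,\cdot)\ge0$ on $[0,\psi_1]$, then $\sigma(\tau^2+2\Phi-\om^2)\ge0$ there.
\item[\rm(ii)] At a first contact with $\psi>0$ and $\varphi>0$, we have
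\begin{equation}\label{touch}
\sigma\big[\Omega_x+\Omega_E(\varphi-p')-\Omega\varphi_E\big]\le0
\end{equation}
for some numbers $\Omega_x,\Omega_E$ obeying the bounds of Lemma \ref{field}.
\item[\rm(iii)] Let $\varphi$ be a positive constant, or let $\varphi=\alpha(x)-\sigma\kappa E>0$ with $|\alpha'|<\kappa\alpha/3$. If there is a first contact, then there is one on the wall.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\tau>0$, we have $B>0$ near the wall. Taylor's formula for the solution and for the leaf gives, uniformly in $x$,
\[
\om-\frac E\psi=\frac{p'\psi}{2\e}+o(\psi),\qquad \Omega-\frac E\psi=\frac{\varphi(x,0)\psi}{2\e}+o(\psi).
\]
This proves the first claim. Suppose that $Z(x,\cdot)\ge0$, and let $\overline E$ be the leaf through $(\overline\psi,E(x,\overline\psi))$. By comparison for ordinary differential equations,
\begin{equation}\label{cross}
\sigma(E-\overline E)\ge0\ \text{ for }\psi<\overline\psi,\qquad \sigma(E-\overline E)\le0\ \text{ for }\psi>\overline\psi,
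\end{equation}
as long as the leaf is positive. At the start of the leaf this gives $\sigma(\tau^2-2B)\ge0$. As $\Omega^2=2B+2\Phi$, we obtain (i).

At a contact, $E-\overline E$ vanishes together with its first derivative. By \eqref{cross} its second derivative vanishes too, and $\sigma(E-\overline E)_{\psi\psi\psi}\le0$. Hence $q=\varphi$ and $\sigma(q_\psi-\Omega\varphi_E)\le0$. On the other hand, $Z\ge0$ for smaller $x$. Passing to the limit along a sequence of backward difference quotients, we get $\sigma(\Omega_x+\Omega_EE_x-\om_x)\le0$. Since $E_x=q-p'$ and $\om_x=q_\psi$, this proves \eqref{touch}.

If $\varphi$ is constant, then $\Omega_x=0$, and \eqref{touch} together with $Z(x,0)\ge0$ forces $p'=\varphi$. In the second case of (iii), the left side of \eqref{touch} equals
\[
\sigma\Omega_x+\sigma(\alpha-p')\Omega_E+\kappa(\Omega-E\Omega_E)\ge\Big(\frac{\kappa\alpha}3-|\alpha'|\Big)\frac{u-\e}\Omega>0.
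\]
So a first contact cannot be interior.
\end{proof}

We can now bound the solution independently of $\e$.

\begin{proposition}\label{unif}
For each finite $X$ there are constants $\mu,c,C$, independent of $\e$, such that for $x<\min(X,X_\e)$,
\begin{gather}
|p'|\le\mu,\qquad q\ge-\mu,\qquad \om\le\Omega^\mu,\qquad c\le U\le C,\label{b1}\\
\om\le C,\qquad|\om^2-\tau^2|\le2\mu u,\qquad u\ge c\min(\psi,1),\qquad|H|\le Ce^{-\beta\psi}.\label{b2}
\end{gather}
If $X_\e<\infty$, the solution extends to $X_\e$ and $\tau(X_\e)=0$.
\end{proposition}

\begin{proof}
Let $D$ bound $\delta$, $1/\delta$ and $|\delta'|$ on $[0,X]$. Fix $x_1<\min(X,X_\e)$ and set $\mu=A(1+\max_{[0,x_1]}U^2)$. We choose $A>\|u_0''\|_\infty$ so large, in terms of $D$, that
\begin{equation}\label{mu}
\frac\mu{U^2}\Big(\delta-\sqrt{2U/\mu}\Big)\ge A\big(D^{-1}-A^{-1/2}\big)>D\qquad\text{on }[0,x_1].
\end{equation}

{\it Step 1. The lower bound.} Consider the first $x$ at which $q$ reaches $-\mu$. If $p'>-\mu$ there, the minimum is interior and \eqref{eqs} gives $q_x>0$, which is impossible. So $p'=-\mu$ and $q\ge-\mu$. Since $u^{-3}-U^{-3}\ge U^{-2}(u^{-1}-U^{-1})$, formula \eqref{dd} yields
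\[
\delta'=-\int_0^\infty(q+\mu)(u^{-3}-U^{-3})d\psi-U^{-3}\int_0^\infty q\,d\psi\le\frac{\tau-\mu\delta}{U^2}.
\]
Integrating $(\om^2)_u\ge-2\mu$ up to $u=U$ gives $\om^2\le2\mu U$. Thus $\delta'<-D$ by \eqref{mu}, a contradiction.

{\it Step 2. The upper bound.} Take $\varphi=\mu$ and $\sigma=1$. Then $Z>0$ for $x=0$ by Lemma \ref{field}(c), and for large $\psi$ because $\om\to0$. At a first contact, Lemma \ref{contact} gives $p'=\mu$ and $F\ge0$, with $m=\mu$. Now $-\om_u=F_u-\mu/\widehat\om$ and $\int F_uu^{-2}du\ge0$. Therefore
\begin{align*}
\delta'&\ge\mu\int_\e^U\frac{1-u^3/U^3}{u^2}\Big(\frac1\om-\frac1{\widehat\om}\Big)du-\mu\int_\e^U\frac{u\,du}{U^3\widehat\om}\\
&\ge\frac\mu{U^2}\Big(\int_\e^U\frac{1-u/U}\om du-\int_\e^U\frac{du}{\widehat\om}\Big)\ge\frac\mu{U^2}\Big(\delta-\sqrt{2U/\mu}\Big).
\end{align*}
This contradicts \eqref{mu}. Hence $p'<\mu$ and $\om<\Omega^\mu$.

{\it Step 3. The remaining estimates.} Since $(U^2)'=-2p'$, Gronwall's lemma bounds $U$, and hence $\mu$. The quantity
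\[
\Theta=\int_0^\infty(U-u)d\psi+\tfrac12\delta U^2
\]
lies between $\frac12\delta U^2$ and $\frac32\delta U^2$. It satisfies $\Theta'=\tau+\frac12\delta'U^2\ge-D^2\Theta$, so $U\ge c$. The bounds on $\om$ follow from $q\ge-\mu$ and Lemma \ref{contact}(i). Monotonicity of $u$ and the constraint give $1/u\le\delta/\psi+1/U$. Comparison with $Ce^{Cx-\beta\psi}$ gives the decay of $H$.

{\it Step 4. Continuation.} For fixed $\e$, the equation $E_x-uE_{\psi\psi}=-p'$ is uniformly parabolic and has a bounded right side. The H\"older and $L^r$ estimates, applied to $E$ near the wall and to $H$ away from it, bound $e^{\beta\psi}H$ in $\mathcal C^{3/2}$. The integral on the left of \eqref{pp} is at least $\delta/U^2$, so $p'$ is bounded in $C^{1/4}$. The Schauder estimates then bound $e^{\beta\psi}H$ in $\mathcal C^{5/2}$. Thus Lemma \ref{loc} can be applied from any station with a uniform length $\ell$, and the local solutions can be stitched until $\tau$ vanishes.
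\end{proof}

\section{The case of a fixed wall}

\begin{proof}[Proof of Theorem \ref{T1}]
{\it Step 1. Existence.} By Proposition \ref{unif} and the interior estimates, $e^{\beta\psi}H^\e$ is bounded in $\mathcal C^{5/2}$ on each region $\psi\ge\psi_1>0$. This holds up to $x=0$ by $(H_u)$. Near the wall, $|\om^\e-\tau^\e|\le C(\e^2+\psi)^{1/4}$. So along a sequence $\e\to0$, the functions $p^\e$, $E^\e$ and $\om^\e$, frozen after $X_\e$, converge locally uniformly on the closed quadrant. We keep this sequence from now on.

Let $x_*>0$ be the first zero of the limit $\tau$, with $x_*=\infty$ if there is none. Then $\liminf X_\e\ge x_*$. The limit solves the equation for $x<x_*$ and inherits the bounds. By the strong maximum principle, $\om>0$ for $\psi>0$ and $x\le x_*$. For $x\le X'<x_*$ and $\psi\le1$ we have $u^\e\ge c\sqrt\psi$, so the constraint passes to the limit.

It remains to bound $q$ near the wall for $x\le X'$, where $u\asymp\sqrt\psi$. Rescale a box $\psi\in[\lambda/2,2\lambda]$ of length $\lambda^{3/2}$ in $x$ to unit size. The equation for $\om$ becomes uniformly parabolic, with coefficients controlled by the interior estimates. In this box $|\om-\tau(x)|\le C\sqrt\lambda$. For a fixed test function $\chi$ of integral one, it follows that
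\[
\frac d{dx}\int\om\chi\,d\psi=\int(\om-\tau)(u\chi_\psi)_\psi d\psi=O(\sqrt\lambda)
\]
in the rescaled variables. So $\om$ oscillates by $O(\sqrt\lambda)$ on the whole box. The gradient estimate gives $|\om_\psi|\le C\lambda^{-1/2}$ in the original variables, that is, $|q|\le C$. For boxes meeting $x=0$, we also use that $\om(0,\cdot)$ is a smooth function of $\sqrt\psi$.

{\it Step 2. Uniqueness.} Consider two attached solutions on $[0,X']$. Put
\begin{gather*}
e=E_1-E_2,\quad \Sigma=p_1-p_2,\quad G=e+\Sigma,\quad J=\int_0^\infty G\,d\psi,\quad\rho=\frac e\psi,\\
k=\frac2{u_1u_2(u_1+u_2)},\qquad k_\infty=\frac2{U_1U_2(U_1+U_2)}.
\end{gather*}
The two constraints say that $g=(k-k_\infty)e+k_\infty G$ has integral zero. Hence
\begin{equation}\label{gG}
\int gG_x=\int(k-k_\infty)ee_x+k_\infty\int GG_x-k_\infty J\Sigma'.
\end{equation}
Define
\begin{gather*}
\mathcal E=\frac12\int(k-k_\infty)e^2+\frac{k_\infty}2\int G^2-k_\infty J\Sigma+KJ^2,\\
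\mathcal D=\int_0^1\psi\rho_\psi^2+\int_1^\infty G_\psi^2,\qquad \mathcal R=\int_0^1\psi^{-1/2}\rho^2.
\end{gather*}
On $(0,1]$ we have $k-k_\infty\asymp\psi^{-3/2}$, and $\Sigma^2\le2\int_0^1(G^2+e^2)$. So for large $K$,
\[
\mathcal E\asymp\int_0^1\psi^{1/2}\rho^2+\int_0^\infty G^2+\Sigma^2+J^2.
\]
The function $(k-k_\infty)_x$ is $O(\psi^{-5/2})$ near the wall and decays exponentially. Also,
\[
|J'|=\Big|\int\Big(\frac{\om_1^2}{u_1}-\frac{\om_2^2}{u_2}\Big)\Big|\le C(\mathcal D+\mathcal R+\mathcal E)^{1/2}.
\]
By \eqref{gG}, for every $\eta>0$ we get
\begin{equation}\label{en}
\mathcal E'\le\int gG_x+\eta\mathcal D+C_\eta(\mathcal R+\mathcal E).
\end{equation}

Next, $G_x=u_1G_{\psi\psi}+\gamma e$, where $|\gamma|\le Ce^{-\beta\psi}/\psi$. The second term contributes at most $C(\mathcal R+\mathcal E)$ to $\int gG_x$. On $(0,1]$ write $gu_1=A\rho+k_\infty\Sigma u_1$, with $A=\psi u_1k$. Since $q_1,q_2$ are bounded, $A\asymp1$ and $|A_\psi|+|\rho_\psi|\le C\psi^{-1/2}$. We have
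\[
\int gu_1G_{\psi\psi}=-A(0)\rho(0)^2-\int(gu_1)_\psi G_\psi,\qquad G_\psi=\rho+\psi\rho_\psi,
\]
and
\[
-\int_0^1A\rho\rho_\psi\le\tfrac12A(0)\rho(0)^2+C\mathcal R.
\]
The principal terms are $-\int_0^1A\psi\rho_\psi^2$ and $-\int_1^\infty u_1kG_\psi^2$. All the others are bounded by
\[
C\int_0^1\psi^{-1/2}(|\rho|+|\Sigma|)(|\rho|+\psi|\rho_\psi|)+C\int_1^\infty e^{-\beta\psi}(|G|+|\Sigma|)|G_\psi|.
\]
Thus \eqref{en} gives $\mathcal E'\le-c\mathcal D+C(\mathcal R+\mathcal E)$.

Finally, $|\rho(\psi)-\rho(\psi')|^2\le\mathcal D|\log(\psi/\psi')|$ on $(0,1]$. Averaging over $\psi'\in[1/2,1]$ and splitting $\mathcal R$ at a small value of $\psi$, we find $\mathcal R\le\eta\mathcal D+C_\eta\mathcal E$. Hence $\mathcal E'\le C\mathcal E$, and $\mathcal E=0$. No attached solution extends beyond $x_*$, because $\tau(x_*)=0$.
\end{proof}

\section{The separation point}

We assume $x_*<\infty$ until the proof of Theorem \ref{T2} is complete. A statement holds \emph{for the approximations} if, for each $x_1<x_*$, it holds for $x\le x_1$ and all small $\e$ in our sequence. The constants must not depend on $x_1$ or $\e$. By \eqref{y} and Proposition \ref{unif}, the height $h(x)=y(x,1)$ satisfies, for the approximations,
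\begin{equation}\label{h}
h+|h'|\le C,\qquad h'=\int_0^1\frac{p'-q}{u^3}d\psi.
\end{equation}

We first show that the pressure gradient is adverse near separation.

\begin{lemma}\label{nondeg}
There are $m_0>0$ and a neighbourhood of $(x_*,0)$ in which $q\ge0$, $p'\ge m_0$ and $\om\ge\Omega^{m_0}$ for the approximations.
\end{lemma}

\begin{proof}
{\it Step 1. An excluded configuration.} We claim that for small $\vartheta>0$ there is no $x$ at which
\begin{equation}\label{excl}
\tau\le\vartheta,\qquad p'\le\vartheta^2,\qquad\om^2\ge\tau^2+2(p')^+(u-\e)\ \text{ for }\psi\le1.
\end{equation}
Indeed, take $m=(p')^+$ in \eqref{wall}. Then $F\le0$ and $\widehat\om\le C\vartheta$. For small fixed $s$ we have $\int_{s/2}^sdu/\om\le h$, so $\int_{s/2}^s\om\,du\ge s^2/(4h)$. Therefore
\[
h'\le\frac2{s^3}\int_{s/2}^sF\,du\le\frac{C\vartheta}{s^2}-\frac1{2hs}.
\]
This contradicts \eqref{h} if we choose first $s$ and then $\vartheta$ small. We also arrange that $\om>\vartheta$ on $\{\psi=1\}$ and on $\{x=0,\ \psi\le1\}$.

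{\it Step 2. Convexity near the wall.} We claim that $p'>0$ whenever $\tau\le\vartheta$, and that
\begin{equation}\label{mono}
\om(x,\psi)\ge\min\big(\om(x,\psi'),\vartheta\big),\qquad0\le\psi'\le\psi\le1.
\end{equation}
Suppose that the first assertion holds on $[0,x']$. For $\eta>0$, maximize
\[
\min\big(\om(x,\psi'),\vartheta\big)-\om(x,\psi)-\eta x
\]
over $x\le x'$ and $\psi'\le\psi\le1$. Assume that the maximum is positive. Then $x>0$, and $\psi$ is an interior local minimum of $\om(x,\cdot)$. So $\om_x(x,\psi)\ge0$. We may assume that $\psi'$ maximizes $\om(x,\cdot)$ on $[0,\psi]$. If $\om(x,\psi')>\vartheta$, the first term is locally constant. Otherwise $\psi'>0$, since $\psi'=0$ would give $\tau\le\vartheta$ and $p'\le0$, and hence $\om_x(x,\psi')\le0$. In both cases the expression increases when $x$ decreases slightly, a contradiction.

So \eqref{mono} holds up to the first station at which $\tau\le\vartheta$ and $p'\le0$. At such a station \eqref{mono} would imply \eqref{excl}. This proves both assertions.

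By \eqref{mono}, $q\ge0$ in a rectangle at $(x_*,0)$ in which $\om<\vartheta/2$. The limit $\om(x_*,\cdot)$ is not constant near $0$. So, after shrinking the rectangle, the strong maximum principle for $q$ shows that the limit solution has $q>0$ there for $\psi>0$. Let $[x_0,x_*]$ be the range of $x$ in this rectangle.

{\it Step 3. A quantitative bound.} Fix $x_0'\in(x_0,x_*)$. For the approximations, $\om\ge c_0>0$ on $[x_0,x_0']\times[0,1]$. Let $c_1=c_0^2/8$. Choose $\psi_1$ so small that $E\le L$ for $\psi\le\psi_1$, where $2L^{3/2}=c_1(x_0'-x_0)$. By Step 2, on the side $[x_0,x_*)\times\{\psi_1\}$ we have
\begin{equation}\label{side}
\om\ge E/\psi_1+c,\qquad\om\ge\tau+c.
\end{equation}
On $[x_0,x_0']\times[0,\psi_1]$ we take $\sigma=-1$ and, for small $\kappa>0$,
\[
\varphi=\kappa\big(E^{3/2}-L^{3/2}+c_1(x-x_0)\big)^+.
\]
Where $\varphi=0$ we have $\Omega=E/\psi$, and $Z>0$ because $q\ge0$ and $p'>0$. This covers $x=x_0$. On the side, $Z>0$ by \eqref{side}.

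At an interior first contact, $\varphi-p'\le\kappa E^{3/2}$ and $\Omega=\om\ge c_0$. By \eqref{touch} and Lemma \ref{field}(a),
\[
0\le\frac{\kappa\sqrt E}\Omega\Big(\sqrt2c_1+\frac{E\varphi}u-\frac{\Omega^2}2\Big),
\]
which is false for small $\kappa$. At a first contact on the wall, $p'=\varphi(x,0)=O(\kappa)$. The last inequality of \eqref{excl} then holds for $\psi\le\psi_1$ by Lemma \ref{contact}(i), and for $\psi_1\le\psi\le1$ by \eqref{mono} and \eqref{side}. This contradicts Step 1.

Hence $p'>m_0$ and $\om>\Omega^{m_0}$ at $x_0'$, where $m_0=\varphi(x_0',0)>0$. For $x\ge x_0'$ we use the constant barrier $m_0$. By Lemma \ref{contact}(iii) only the side and the wall need to be checked, and the same arguments apply.
\end{proof}

Near $(x_*,0)$ we may now define $M$ by $\Omega^M=\om$, with $M^\e=(p^\e)'$ on the wall. Then $m_0\le M^\e\le\mu$, and $M^\e\to M$ locally uniformly away from the wall. From now on we translate $x$ so that $x_*=0$.

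By Lemma \ref{contact}(i), the limit satisfies $\om^2\asymp\tau^2+u$. Since $\psi=\int u\,du/\om$, this gives
\begin{equation}\label{size}
\om\asymp\tau+\psi^{1/3},\qquad E\asymp\tau\psi+\psi^{4/3},\qquad\tau\le C|x|^{1/4}.
\end{equation}
For the last bound, note that $E_x\ge-\mu$ implies $c\tau\psi\le E(0,\psi)+\mu|x|$, and take $\psi=|x|^{3/4}$.

\begin{lemma}\label{limit}
There is $m>0$ such that $p'\to m$ essentially as $x\uparrow0$, and
\begin{equation}\label{par}
\om^2=\tau^2+(2m+o(1))u\qquad\text{as }(x,\psi)\to(0,0).
\end{equation}
Moreover, $\tau=o(|x|^{1/4})$.
\end{lemma}

\begin{proof}
Let $m^+$ be the infimum of the numbers that bound $M^\e$ from above, for the approximations, in some neighbourhood of the origin. Define $m^-$ in the same way with lower bounds. We shall prove that $m^-=m^+$.

{\it Step 1. Both values are seen at every scale.} Let $S_R=[-TR^4,0]\times\{R^3\}$. By \eqref{size}, $E\le L:=C_1T^{1/4}R^4$ on the strip below $S_R$, for $T\ge1$ and small $R$. Fix $T$ with $T^{3/4}>12C_1/m_0$. We claim that
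\begin{equation}\label{seen}
\max_{S_R}M\to m^+,\qquad\min_{S_R}M\to m^-\qquad\text{as }R\to0.
\end{equation}
Otherwise there are $\sigma=\pm1$ and $\gamma\in(0,m_0/4)$ such that $\sigma(m^\sigma-M)>2\gamma$ on $S_R$ for arbitrarily small $R$. Let $0<\nu<\gamma/2$. Choose $R_0$ such that $\sigma(M^\e-m^\sigma)\le\nu/2$ for $|x|\le R_0^4$ and $\psi\le R_0^3$. For $R\ll R_0$, we use on the strip the barrier
\[
\varphi=m^\sigma+\sigma\Big[\nu+\gamma\Big(1-\frac EL\Big)-(\gamma+2\nu)\Big(1+\frac x{TR^4}\Big)\Big].
\]
The bracket lies in $(-2\gamma,2\gamma)$, and it is at least $\nu$ when $x=-TR^4$. So $\varphi\ge m_0/2$, and $Z>0$ initially and on the side. By the choice of $T$, Lemma \ref{contact}(iii) applies with $\kappa=\gamma/L$.

At a first contact on the wall, $p'=\varphi(x,0)$ and $\sigma(p'-m^\sigma)\ge-\nu$. Take $m=p'$ and $\psi_1=1$ in \eqref{wall}. Lemma \ref{contact}(i), applied to $\varphi$ and to the constant $m^\sigma+\sigma\nu$, gives
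\[
\sigma(\widehat\om^2-\om^2)\ge
\begin{cases}
2\kappa\int_\e^uE\,du,&\psi\le R^3,\\
-4\nu u,&R^3\le\psi\le R_0^3.
\end{cases}
\]
Let $u_R=u(x,R^3)\asymp R^2$. In the first range, $\sigma F\ge0$, and $\sigma F\ge c\gamma R$ for $u\in[u_R/2,u_R]$. In the second range, $\om,\widehat\om\ge c\sqrt u$. So $\sigma F\ge-C\nu\sqrt u$ there, and the weight in \eqref{wall} is at most $Cu^{-3}$. The range $\psi\ge R_0^3$ and the boundary term are bounded in terms of $R_0$. Thus
\[
\sigma h'\ge(c\gamma-C\nu)R^{-3}-C(R_0).
\]
This contradicts \eqref{h} if $\nu/\gamma$ and then $R$ are small.

So there is no contact. The bracket is at most $-\nu/2$ for $x$ close to $0$. Hence $\sigma(M^\e-m^\sigma)\le-\nu/2$ near the origin, against the definition of $m^\sigma$. This proves \eqref{seen}.

{\it Step 2. The two values agree.} By \eqref{size} and the interior estimates, a sequence of rescalings $R^{-4}E(R^4x,R^3\psi)$, $R\to0$, converges on $(-\infty,0]\times(0,\infty)$, together with its $\psi$-derivatives. The limit solves $E_x=q-P(x)$, and both $P$ and $M$ take values in $[m^-,m^+]$. By \eqref{seen}, $M$ attains both $m^-$ and $m^+$ on every segment $S_r$.

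Write $m=m^-$ and consider
\[
b=\frac{\om^2}2-mu,\qquad g=\psi-\int_0^u\frac{s\,ds}{\sqrt{2b+2ms}}.
\]
The inequality $M\ge m$ says that $b,g\ge0$. Equality holds exactly when $b=0$ or $g=0$. Each of $b,g$ is a function $I(\psi,E,\om)$ that is constant along the solutions of $uE_{\psi\psi}=m$. Both satisfy $I_\om>0$ and $I_E<0$, where $g$ is considered only on $\{b>0\}$. For $W(x,\psi)=I(\psi,E,\om)$ we therefore have $W_\psi=I_\om(q-m)/u$ and
\[
W_x-I_\om\Big(\frac{uW_\psi}{I_\om}\Big)_\psi-\frac{uI_E}{I_\om}W_\psi=I_E(m-P)\ge0.
\]

By the strong maximum principle there is $x_b\in[-\infty,0]$ such that $b=0$ for $x\le x_b$ and $b>0$ for $x>x_b$. If $M=m$ at a point with abscissa $\overline x>x_b$, then $g$ vanishes there, and hence for all $x\in(x_b,\overline x]$. In either case, $M=m$ at one point implies $M=m$ everywhere upstream of it. Using $S_r$ with $r\to0$, we get $M\equiv m$. Thus $m^+=m^-$.

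{\it Step 3. Conclusion.} The limit of $p'$ follows, and \eqref{par} follows from Lemma \ref{contact}(i). By \eqref{par}, every rescaled limit has $q=m=P$. So it does not depend on $x$, and $\om^2=2mu$ throughout, as at $x=0$. Evaluating at $x=-1$ gives $\tau(-R^4)=o(R)$.
\end{proof}

The scaling $E\mapsto\lambda E(\lambda^{1/2}x,\psi)$ reduces us to $m=1$. We set
\[
R=|x|^{1/4},\quad z=(6\psi)^{1/3},\quad a=y_z=\frac{z^2}{2u},\quad f=za_z,\quad\Xi=za-y=\int_0^zf\,dz,
\]
and regard all functions as functions of $(x,z)$. Note that
\begin{equation}\label{af}
E=\frac{z^4}{8a^2},\qquad f=2a\Big(1-\frac{a^2\om}z\Big).
\end{equation}
For the parabola $u=\tau y+y^2/2$ we have $\om=y+\tau$ and $\om^3=z^3+3\tau^2y+\tau^3$. By \eqref{par}, the values of $u$, $\om$ and $y$ at a given $z$ are those of this parabola up to factors $1+o(1)$. Consequently, as $(x,z)\to(0,0)$,
\begin{equation}\label{near}
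|a-1|+|f|+\frac{|\Xi-\tau|}z\le C\frac{\tau^2}{z^2}+o(1)\qquad\text{for }z\ge\tau(x).
\end{equation}

Thus $\Xi$ measures the wall shear, and we need to estimate $f$. The next lemma shows that $f$ controls the solution locally, whatever the pressure. Let
\[
Q(x,z)=[x-2z^4,x]\times[z/4,4z],\qquad Q'(x,z)=[x-z^4,x]\times[z/2,2z].
\]

\begin{lemma}\label{lin}
Let $E$ solve $E_x=q-p'$ on $Q(0,1)$, with $|p'|\le2$, $1/2\le a\le2$ and $|f|\le S\le1$. Put $c_0=a(0,1)^{-2}$ and $e=E-c_0z^4/8$. Then $q-c_0^{3/2}$, $e$, and each $\psi$-derivative of $e$ are $O(S)$ on $Q'(0,1)$.
\end{lemma}

\begin{proof}
By \eqref{af}, $E=c(x)z^4/8+O(S)$ and $\om=c(x)z+O(S)$, where $c(x)=a(x,1)^{-2}$. For a fixed test function $\chi\ge0$,
\[
\frac d{dx}\int\om\chi\,d\psi=-\int q\chi_\psi d\psi=\int\Big(u\om\chi_{\psi\psi}+\frac{\om^2}u\chi_\psi\Big)d\psi.
\]
The right side vanishes on the profiles $cz^4/8$, for which $q$ is constant. So it is $O(S)$, and $c(x)=c_0+O(S)$. Hence $e$ and $e_\psi$ are $O(S)$. With $\overline u=\sqrt{c_0}\,z^2/2$, we have
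\begin{equation}\label{lineq}
q-c_0^{3/2}=ue_{\psi\psi}+\frac{2c_0^{3/2}e}{\overline u(u+\overline u)},\qquad(e_\psi)_x=q_\psi.
\end{equation}
The coefficients are controlled by the interior estimates. The $L^r$ estimates for $e_\psi$ and its $\psi$-derivatives complete the proof.
\end{proof}

Let $\eta\in(0,1)$, to be fixed below. By \eqref{near} and $\tau=o(R)$, there is $z_0>0$ such that for $z\le z_0$ the rescaled Lemma \ref{lin} applies on $Q(0,z)$, and
\[
S(z):=\sup_{Q(0,z)}|f|\le\eta.
\]
For $R\le z\le z_0$, the pressure cancels in the identity
\[
\big[E(\cdot,z)\big]_x^0=\big[E(\cdot,R)\big]_x^0+\int_x^0\big(q(x',z)-q(x',R)\big)dx'.
\]
Applying Lemma \ref{lin} on the boxes $Q(0,2^jR)$, $j\ge0$, we get
\[
|a(x,z)-a(0,z)|\le C(R/z)^4\sum_{2^jR\le z}S(2^jR).
\]
Now let $z_1\le R\le z_2\le z_0$. Since $\Xi(\cdot,R)=Ra(\cdot,R)+\int_R^{z_2}a\,dz-y(\cdot,z_2)$, it follows that
\begin{multline}\label{key}
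\big|\Xi(x,z_1)+y(x,z_2)-y(0,z_2)\big|\\
\le\int_{z_1}^R|f(x,z)|dz+\int_0^R|f(0,z)|dz+CR\sum_{2^jR\le z_2}8^{-j}S(2^jR).
\end{multline}
Here $y(\cdot,z_2)$ is continuous up to $x=0$ by \eqref{size}, and Lipschitz by \eqref{y}.

\begin{lemma}\label{rate}
If $\eta$ is small, then near the origin
\begin{equation}\label{fin}
\tau(x)\le C|x|,\qquad\min(|f|,\eta)\le C(1+R/z)^{7/6}(z+R)^{7/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $s>0$ define
\[
w_s=(1+R/z)^{7/6}(z+R+s)^{7/2},\qquad\Lambda_s=\sup_{[-2z_0^4,0]\times(0,4z_0]}\frac{\min(|f|,\eta)}{w_s}<\infty.
\]

{\it Step 1. The estimate of $\tau$.} In \eqref{key} take $z_2=z_0$ and $z_1=K\tau(x)$, with $K=K(\eta)$ large. For $x$ near $0$ we have $z_1\le R$. By \eqref{near}, $\Xi(x,z_1)\ge\tau/2$, and $|f|\le\eta$ in both integrals. Put $\ell=\Lambda_s(R+s)^{7/2}$. The right side of \eqref{key} is then at most
\[
C\int_0^R\min\big(1,\ell(R/z)^{7/6}\big)dz+CR\sum_{j\ge0}8^{-j}\min\big(1,\ell2^{7j/2}\big)\le CR\ell^{6/7}.
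\]
So, in a neighbourhood of $0$ independent of $s$,
\begin{equation}\label{tau}
\tau(x)\le C(z_0)|x|+C\Lambda_s^{6/7}R(R+s)^3,
\end{equation}
where $C$ depends on neither $\eta$ nor $s$. If $\Lambda_s$ stays bounded as $s\downarrow0$, then \eqref{fin} follows. Assume therefore that $\Lambda_s\to\infty$. For small $s$ the second term of \eqref{tau} dominates, and
\begin{equation}\label{tz}
\tau(x)/z\le C\big(\Lambda_sw_s(x,z)\big)^{6/7}\qquad\text{for all }z>0.
\end{equation}

{\it Step 2. The choice of points.} Let $s_n\to0$. Choose $(x_n,z_n)$ such that
\[
d_n:=\min\big(|f(x_n,z_n)|,\eta\big)\ge\tfrac12\Lambda_{s_n}w_{s_n}(x_n,z_n).
\]
Then $(x_n,z_n)\to(0,0)$. By \eqref{tz} and \eqref{near}, $d_n\le Cd_n^{12/7}+o(1)$ when $\eta$ is small. We fix $\eta$ so that also $C\eta^{5/7}\le1/2$. Then $d_n\to0$, and $d_n=|f(x_n,z_n)|$ for large $n$.

{\it Step 3. The blow-up.} Write $x=x_n+z_n^4t$, $z=z_n\zeta$ and $r=1+\zeta+|t|^{1/4}$, for $t\le0$ and $\zeta>0$. Since $R\le|x_n|^{1/4}+z_n|t|^{1/4}$, we have
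\[
\Lambda_{s_n}w_{s_n}(x,z)\le Cd_n\zeta^{-7/6}r^{14/3}.
\]
On each compact set, this bounds $|f|$ for large $n$, and $a\to1$ by \eqref{tz} and \eqref{near}. Define
\[
e_n(t,\zeta)=\frac1{d_n}\Big(z_n^{-4}E(x,z)-\frac{\zeta^4}{8a(x_n,z_n)^2}\Big).
\]
We estimate the variation of $a$ along the path from $(0,1)$ to $(0,r)$, then to $(t,r)$, then to $(t,\zeta)$. On the first and last pieces we integrate $f/\zeta$. On the middle piece we use Lemma \ref{lin}. On each compact set and for large $n$, this gives
\begin{equation}\label{growth}
|e_n|+|\zeta\partial_\zeta e_n|\le C\zeta^{17/6}\big(1+\zeta+|t|^{1/4}\big)^{14/3},
\end{equation}
with $C$ independent of the compact set.

By Lemma \ref{lin} and \eqref{lineq}, a subsequence of $\partial_\zeta e_n$ converges locally uniformly, with all its $\zeta$-derivatives. The bound \eqref{growth} is small near $\zeta=0$, so $e_n$ itself converges locally uniformly to a function $e$. Passing to the limit in \eqref{lineq}, we find
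\begin{equation}\label{L}
\partial_t\partial_\zeta e=\partial_\zeta\mathcal Le,\qquad\mathcal L=2\zeta^{-2}\partial_\zeta^2-4\zeta^{-3}\partial_\zeta+4\zeta^{-4}.
\end{equation}
Lemma \ref{liou} in the Appendix shows that $e/\zeta^4$ is constant. But \eqref{af} and $|f(x_n,z_n)|=d_n$ give $|\partial_\zeta(e/\zeta^4)|=1/4$ at $(0,1)$. This contradiction proves the lemma.
\end{proof}

We can now conclude.

\medskip
\begin{proof}[Proof of Theorem \ref{T2}]
Part (i) follows from Lemma \ref{limit}, on integrating \eqref{par} with $\om=u_y$. Part (ii) is contained in Lemma \ref{rate}.

For (iii), take $z_1=K|x|$ in \eqref{key}, with $K$ large. By (ii) and \eqref{near}, we have $|\Xi(x,z_1)-\tau|\le(C/K+o(1))|x|$, and $|f|\le\eta$ in the integrals. Then \eqref{fin} gives
\[
\big|\tau(x)+y(x,z_2)-y(0,z_2)\big|\le C\big(K^{-1/6}+z_2^{1/2}+o(1)\big)|x|.
\]
By \eqref{y} and (i), $y(\cdot,z_2)$ has a left derivative at $0$ if $\delta$ has one. Divide by $|x|$, and let $x\uparrow0$, then $K\to\infty$, then $z_2\to0$. We find that $\tau(x)/|x|$ and $y_x(0,z_2)$ converge to the same limit. Undoing the normalization of $m$ gives the formula.
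\end{proof}

\begin{proof}[Proof of Proposition \ref{T3}]
We return to the original coordinate $x$. Suppose that $x_*>1/K$ along a sequence $K\to\infty$, and work on $[0,1/K]$. Choose $m_0,\psi_1>0$ such that $u_0''\ge2m_0$ for $\psi\le2\psi_1$.

By uniqueness we may choose the approximations freely. Let $\delta_\e'$ increase from its initial value to $K$ on a short initial interval, and equal $K$ afterwards. For fixed $\e$ and $K$, the $\mathcal C^{3/2}$ bound in Proposition \ref{unif} does not depend on the length of this interval. By \eqref{pp}, we can make it so short that $p'>m_0$ on it.

Step 1 of Proposition \ref{unif} uses only a lower bound on $\delta'$. So do the resulting bounds on $U$, $1/U$, $\om$, $1/u$ and $H$. All these estimates are therefore uniform in $K$. Quadratic barriers for $H_x=uH_{\psi\psi}$ show that $H$ tends to its initial value as $K\to\infty$, locally uniformly in $\psi>0$ and uniformly in $\e$. The same holds for $p$, since $p'\ge-C$ and $p\le H$. It then holds for $\om$, since $\om_\psi$ is locally bounded below.

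Thus $\om>\Omega^{m_0}$ on the side $\psi=\psi_1$ when $K$ is large and $\e$ is small. At a first contact with this lower barrier, Lemma \ref{contact} gives $p'=m_0$ and $F\le0$ for $\psi\le\psi_1$. By \eqref{dd} and \eqref{wall},
\[
K=\delta_\e'\le m_0\int_{\psi_1}^\infty(u^{-3}-U^{-3})d\psi+\frac{\om}{u^2}(x,\psi_1)\le C,
\]
which is impossible. So the limit satisfies $\om^2\ge2m_0u$, and hence $u\ge c\psi^{2/3}$, for $\psi\le\psi_1$. Dominated convergence in the constraint now gives $\delta(1/K)\to\delta(0)$. This is absurd, since $\delta(1/K)=\delta(0)+1$.
\end{proof}

\appendix
\section{Appendix}

We prove the Liouville theorem used in Lemma \ref{rate}. An Abel transform turns \eqref{L} into the heat equation.

\begin{lemma}\label{liou}
Let $e$ and its $\zeta$-derivatives be continuous on $(-\infty,0]\times(0,\infty)$. If $e$ satisfies \eqref{L} and the bound \eqref{growth}, then $e=c\zeta^4$ for a real constant $c$.
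\end{lemma}

\begin{proof}
Put $\pi(t)=\int_0^t\mathcal Le(t',1)dt'-e(t,1)$. Then $\partial_t(e+\pi)=\mathcal Le$. In the variable $\xi=\zeta^4$, define
\[
\mathcal Ag(\xi)=\frac1{\Gamma(\frac14)\Gamma(\frac34)}\int_0^1g(\theta\xi)\,\theta^{-1/4}(1-\theta)^{-3/4}d\theta.
\]
For complex $j$ with $\operatorname{Re}j>-3/4$,
\[
\mathcal A\xi^j=\frac{\Gamma(j+\frac34)}{\Gamma(\frac34)\Gamma(j+1)}\xi^j,\qquad\mathcal L\xi^j=32\big(j-\tfrac14\big)\big(j-\tfrac12\big)\xi^{j-1}.
\]
In particular $\mathcal A1=1$. With $s=\sqrt\xi$, the identity
\[
\mathcal A\mathcal L=8\,\partial_s^2\mathcal A
\]
holds on $\xi^j$ for $\operatorname{Re}j>1/4$. By Mellin inversion it holds on $C_c^\infty(0,\infty)$. As $\mathcal Ag(\xi)$ involves only values on $(0,\xi)$, it holds for all smooth functions vanishing near $0$.

Let $\chi_\rho(\xi)=\chi(\xi/\rho)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then
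\[
\partial_t\mathcal A\big(\chi_\rho(e+\pi)\big)=8\,\partial_s^2\mathcal A(\chi_\rho e)+\mathcal A\big([\chi_\rho,\mathcal L]e\big).
\]
By \eqref{growth}, the commutator is $O(\rho^{17/24-1})$, and it is supported in $[\rho,2\rho]$. Its image under $\mathcal A$ is therefore $O(\rho^{17/24-1/4})$ on compact subsets of $\{\xi>0\}$. Letting $\rho\to0$, we see that $V=\mathcal Ae+\pi$ solves $V_t=8V_{ss}$ for $s>0$.

The derivative $V_s$ solves the same equation, and \eqref{growth} gives
\[
|V_s|\le Cs^{5/12}\big(1+s+|t|^{1/2}\big)^{7/3}.
\]
So its odd extension in $s$ solves the heat equation on $(-\infty,0)\times\mathbb R$, with growth of parabolic degree $11/4<3$. By the derivative estimates for the heat equation, it is a polynomial of parabolic degree at most two. Being odd, it is a constant multiple of $s$. Since $\mathcal Ae$ vanishes at $\xi=0$, it is a constant multiple of $\xi$. The Abel operator $\mathcal A$ is injective, so the same is true of $e$.
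\end{proof}

\end{document}
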